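\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}{\mathop{}\!\mathrm d}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\sd}{\mathrm{sd}}
\DeclareMathOperator{\e}{e}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\per}{per}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Zeros of additive twists of Maa{\ss} form $L$-series}
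\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limiting distribution of the zeros of bounded height of the additive twists by $a/q$ of a holomorphic or Maa{\ss} newform, when $a$ varies and $q$ is a single large prime. At the scale $1/\log q$ the $L$-series converges in law to a Gaussian entire function. We obtain all $n$-level densities, unconditionally and with no restriction on Fourier support, as well as the law of the distance from a zero to the critical line. At intermediate scales the zeros form a determinantal process. For almost all self-dual twists of a holomorphic form of non-square level, the proportion of zeros on the critical line tends to $1/\sqrt3$. The proofs combine the dynamics of the geodesic flow with expansion in $\SL(2,\F_q)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Central values and zeros}

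Fix a cuspidal newform $\phi$ for $\Gamma_0(N)$ with trivial nebentypus, either holomorphic or a Maa{\ss} form of weight $0$. Let $\lambda(n)\in\R$ be its Hecke eigenvalues, in the unitary normalization, and let $C_\phi>0$ be the mean value of $\lambda(n)^2$. For $x\in\Q$ the additive twist
$$ L(s,x):=\sum_{n\ge1}\frac{\lambda(n)\e(nx)}{n^s},\qquad \e(x):=e^{2\pi ix}, $$
extends to an entire function of $s$. It has a functional equation, but in general no Euler product.

For weight $2$ the central value $L(1/2,a/q)$ is a modular symbol, and Mazur and Rubin~\cite{MR} conjectured that it is asymptotically normal when $a$ varies and $q\to\infty$. On average over $q$ this was proved by Petridis and Risager~\cite{PR}. Other proofs and extensions to higher weight are in~\cite{BD,LS,No}. Drappeau and Nordentoft~\cite{DN} extended the conjecture to Maa{\ss} forms and proved its averaged version in level $1$; see also~\cite{BDL}. The average over $q$ was recently removed for modular symbols~\cite{FD}.

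As noted in~\cite{DN}, a normal law sets additive twists apart from Euler products, whose central values should be log-normal. For Euler products, that prediction comes with a second one about zeros: they should lie on the critical line and follow random matrix statistics~\cite{KS}. The $n$-level densities which express this are known in the classical families only for test functions of restricted Fourier support; see for instance~\cite{ILS}. It is natural to ask what replaces the second prediction for additive twists. The purpose of this paper is to answer this question.

\subsection{Statement of results: a fixed denominator}

In this subsection $q$ tends to infinity through the primes, and $x$ is chosen uniformly in
$$ \Omega_q:=\{a/q: 1\le a<q\}. $$
For $\tau\in\R$ and $\cL:=\log q$, we consider the random entire function
\begin{equation}\label{eq:F}
 F_\tau(z):=\frac{e^{z}}{\sqrt{C_\phi\cL}}\,L\Big(\frac12+i\tau+\frac z{\cL},x\Big).
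\end{equation}
Let $B$ be a two-sided complex Brownian motion with $\EE|B(1)|^2=1$. The Gaussian entire function of the Paley--Wiener space, and its covariance, are
$$ \cG(z):=\int_{-1}^1e^{zu}\df B(u),\qquad K(z,w):=\EE\,\cG(z)\overline{\cG(w)}=\frac{2\sinh(z+\bar w)}{z+\bar w}. $$
Spaces of holomorphic functions carry the topology of locally uniform convergence.

\begin{thm}[Local law]\label{thm:local}
Let $\tau_1,\dots,\tau_r\in\R$ have distinct absolute values. Then $(F_{\tau_1},\dots,F_{\tau_r})$ converges in law to $r$ independent copies of $\cG$.
\end{thm}

The value $F_0(0)$ is the normalized central value, so this contains the prime case of \cite[Conjecture~1.1]{DN}. Our interest is in the zeros $(z_j)$ of $F_\tau$, which we list with multiplicity.

\begin{thm}[$n$-level densities]\label{thm:levels}
For every $\tau\in\R$, $n\ge1$ and every continuous $f:\C^n\to\C$ of compact support,
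$$ \frac1{q-1}\sum_{x\in\Omega_q}\ \sum_{j_1,\dots,j_n\ \mathrm{distinct}}f(z_{j_1},\dots,z_{j_n})\longrightarrow\int_{\C^n}f\cdot\frac{\per(M_2-M_1M_0^{-1}M_1^*)}{\det(\pi M_0)}. $$
The integral is with respect to Lebesgue measure. At the point $(w_1,\dots,w_n)$, the $(k,l)$ entries of $M_0,M_1,M_2$ are the values of $K$, $\partial_zK$, $\partial_z\partial_{\bar w}K$ at $(w_k,w_l)$.
\end{thm}

For $n=1$ the density is
\begin{equation}\label{eq:R1}
 R(z)=\frac1{4\pi}\Big(\frac1{u^2}-\frac4{\sinh^2 2u}\Big),\qquad u=\Re z.
\end{equation}
The next statement concerns individual twists. Let $N(T,x)$ be the number of zeros $\beta+i\gamma$ of $L(s,x)$ with $0\le\beta\le1$ and $|\gamma|\le T$. For fixed $T>0$ it is asymptotic to $\frac{2T}\pi\log q$, by Lemma~\ref{lem:total}.

\begin{thm}[Distance to the critical line]\label{thm:distance}
Fix $T,v>0$. Among the zeros counted by $N(T,x)$, the proportion which satisfy $|\beta-\frac12|\le v/\log q$ converges in probability to
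$$ \coth 2v-\frac1{2v}. $$
In particular, the proportion on the critical line converges in probability to $0$.
\end{thm}

Further from the line, the limiting process is determinantal.

\begin{thm}[Intermediate scales]\label{thm:meso}
Let $\tau\in\R$, and let $H=H(q)\to\infty$ with $H=o(\log q)$. The zeros of $z\mapsto L(\frac12+i\tau+\frac zH,x)$ in $\{\Re z>0\}$ converge in law to the determinantal point process with kernel $\pi^{-1}(z+\bar w)^{-2}$.
\end{thm}

\subsection{Critical zeros of self-dual twists}

Suppose that $\phi$ is holomorphic and that $Na^2\equiv1\pmod q$. The functional equation then relates $L(s,a/q)$ to $\overline{L(1-\bar s,a/q)}$, and a constant multiple of this series satisfies all the axioms of the Selberg class except the Euler product. We call these twists self-dual, and put
$$ \Omega^{\sd}_Q:=\{a/q\in\Q/\Z:\ Q<q\le2Q,\ Na^2\equiv1\ (\mathrm{mod}\ q)\}. $$
Let $N_0(T,x)$ be the number of zeros counted by $N(T,x)$ which have $\beta=1/2$.

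\begin{thm}[Proportion of critical zeros]\label{thm:sd}
Let $\phi$ be holomorphic, of level $N$ which is not a square, and fix $T>0$. For $x$ uniform in $\Omega_Q^{\sd}$ and $Q\to\infty$,
$$ \frac{N_0(T,x)}{N(T,x)}\longrightarrow\frac1{\sqrt3}\qquad\text{in probability.} $$
The same holds if $N_0$ counts only simple zeros.
\end{thm}

This should be compared with a theorem of Bombieri and Hejhal~\cite{BH}. Under the Riemann hypothesis and a spacing hypothesis, a \emph{fixed} real combination of Euler products with a common functional equation has almost all its zeros on the line as the height grows. Theorem~\ref{thm:sd} shows that a different law holds when the conductor grows instead.

\begin{rem}
Our results concern bounded heights and come with no rate of convergence. The primality of $q$ is essential only in Proposition~\ref{prop:indep}. We do not reach the finer conjecture of Mazur and Rubin that modular symbols with a fixed denominator equidistribute in residue classes, for which see~\cite{HY}. Nothing is proved about the zeros of the multiplicative twists of $\phi$.
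\end{rem}

\subsection{Context and overview}

We cut the Dirichlet series into smooth blocks $n\asymp e^j$. Each block is the value of a bounded function at time $j$ along the geodesic from $\infty$ to $x$. The functional equation turns the blocks with $j>\log q$ into blocks with $j\le\log q$ at a dual point $\tilde x$, so that $L(s,x)$ is a sum of two halves (Section~\ref{sec:background}). In Section~\ref{sec:half} we show that each half is Gaussian. We use the product argument of Salem and Zygmund~\cite{SZ}, in the form given by McLeish~\cite{Mc}, together with the ergodic theorem.

In Section~\ref{sec:indep} we show that the two halves are independent, by the flattening theorem of Bourgain and Gamburd~\cite{BG}. The use of expansion to decouple a residue from its inverse is not new. It appears in~\cite{Bo} and in work on Zaremba's conjecture~\cite{MMS,Sh}, and decorrelation of modular inverses is also the basis of~\cite{FD}.

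Section~\ref{sec:limit} contains the convergence to Gaussian analytic functions. The laws of the zeros of these limits are known~\cite{HKPV,PV}. The limit in Theorem~\ref{thm:meso} was found in~\cite{BDIM} for Dirichlet series with independent random coefficients, and $1/\sqrt3$ is Dunnage's constant for random trigonometric polynomials~\cite{Du}. For self-dual twists we view roots of quadratic congruences as tops of geodesics, as in~\cite{MW}.

Convergence in law does not give Theorem~\ref{thm:levels}, because a few twists could have a large cluster of zeros. We exclude this in Section~\ref{sec:clusters}. A cluster of $k$ zeros forces about $\log k$ nearly independent pieces of the series to be small at once, and this has probability $O(k^{-A})$ for every $A$. In Section~\ref{sec:count} we integrate the local laws over the height to prove Theorems~\ref{thm:distance} and~\ref{thm:sd}.

\subsection{Notation}

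We write $s=\sigma+it$. Implied constants may depend on $\phi$, on the fixed heights and test functions, and on the compact sets in which $s$ or $z$ vary. To treat both families together, we put $Q=q$ for $\Omega_q$, and we always take $\cL=\log Q$, including in~\eqref{eq:F}. The symbols $\PP$ and $\EE$ refer to the uniform measure on the family, or to the law of $B$. The parameter $Q$ is always assumed large.

\section{Background}\label{sec:background}

\subsection{The unit tangent bundle}

Let $\cX=\Gamma_0(N)\backslash\SL(2,\R)$, with its invariant probability measure $m$ and a metric induced by a left-invariant Riemannian metric. By $\|\cdot\|_\Lip$ we mean the sum of the supremum norm and the Lipschitz constant. Put
$$ n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}. $$
Right translation by $a(e^{-u})$ expands distances by a factor $O(e^{|u|})$. The geodesic flow is mixing and the horocycle flow is ergodic. Moreover there is $c_0\in(0,1]$ such that, for $f$ on $\R/\Z$, $\Psi$ on $\cX$ and $0<y\le1$,
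\begin{equation}\label{eq:horo}
 \int_0^1f(x)\Psi(n(x)a(y))\df x=m(\Psi)\int_0^1f(x)\df x+O\big(y^{c_0}\|f\|_\Lip\|\Psi\|_\Lip\big).
\end{equation}
This is the standard consequence of exponential mixing~\cite{Ra} obtained by thickening the horocycle; see \cite[\S2.4]{KM}. In particular, $\int_0^1\Psi(n(x)a(y))\df x\to m(\Psi)$ as $y\to0$ whenever $\Psi$ is bounded and continuous almost everywhere.

\subsection{Additive twists}

We use three classical properties of $\phi$.

\smallskip\noindent\emph{Rankin--Selberg.} We have
\begin{equation}\label{eq:RS}
 \sum_{n\le X}\lambda(n)^2=C_\phi X+O(X^{3/4}).
\end{equation}

\smallskip\noindent\emph{The functional equation} \cite[Appendix~A]{KMV}. Let $x=a/q$ with $(aN,q)=1$, and define $\tilde x=\tilde a/q$ by $Na\tilde a\equiv-1\pmod q$. The functions $L^\pm(s,x)=\frac12(L(s,x)\pm L(s,-x))$ are entire, of polynomial growth in vertical strips, and
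\begin{equation}\label{eq:FEpm}
 L^\pm(s,x)=q^{1-2s}X^\pm(s)L^\pm(1-s,\tilde x).
\end{equation}
Here $X^\pm(s)$ does not depend on $x$. Up to sign, it is $N^{1/2-s}$ times the quotient of a gamma factor at $1-s$ by the same factor at $s$. It is holomorphic and of polynomial growth in vertical strips for $\sigma<3/4$, it has modulus $1$ on $\sigma=1/2$, and $X^\pm(1/2)\in\{1,-1\}$. With $\kappa_\pm=\frac12(X^+\pm X^-)$ we get
\begin{equation}\label{eq:FE}
 L(s,x)=q^{1-2s}\sum_\pm\kappa_\pm(s)L(1-s,\pm\tilde x),
\end{equation}
where
\begin{equation}\label{eq:kappa}
 |\kappa_+|^2+|\kappa_-|^2=1\ \text{ on }\sigma=\tfrac12,\qquad \kappa_+(\tfrac12)\kappa_-(\tfrac12)=0.
\end{equation}
If $\phi$ is holomorphic then $\kappa_-=0$, and $\kappa_+$ has no zero or pole in $0\le\sigma\le1$.

\smallskip\noindent\emph{The Kirillov model} (see \cite[\S2]{BlH}). There is an integer $d\ge1$ such that every smooth $w$ supported in $[e^{-1},e]$ gives rise to a function $\Phi_w$ on $\cX$ with
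\begin{equation}\label{eq:Kir}
 \Phi_w(n(x)a(y))=\sum_{n\ge1}\frac{\lambda(n)}{\sqrt n}\e(nx)w(ny),\qquad\|\Phi_w\|_\Lip\ll\|w\|_{C^d}.
\end{equation}
Indeed $w$ is a smooth vector in the Kirillov model of the representation generated by $\phi$. The Lie algebra acts there by differential operators, and a cuspidal vector is bounded by a Sobolev norm.

\subsection{The two families}\label{sec:families}

Both families are stable under $x\mapsto-x$ and $x\mapsto\tilde x$, and on $\Omega_Q^\sd$ we have $\tilde x=-x$. We claim that in both cases
\begin{equation}\label{eq:spacing}
 \PP(x\in I)\ll1/Q\qquad\text{for every arc $I\subset\R/\Z$ of length $1/Q$.}
\end{equation}
This is clear for $\Omega_q$. For $\Omega_Q^\sd$, where $N$ is not a square, consider the quadratic forms
$$ [Nq,-2Na,-b],\qquad a,b,q\in\Z,\quad Na^2+bq=1. $$
These are the integral forms of discriminant $4N$ whose first two coefficients are divisible by $N$ and $2N$. They make up finitely many $\Gamma_0(N)$-orbits, so the associated set $\mathcal M$ of geodesics of the upper half-plane lies above finitely many closed geodesics. For $q\ge1$, the geodesic attached to the form is the half-circle with center $a/q$ and radius $1/(q\sqrt N)$.

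Let $I\subset(1,2]$ be an interval of positive length. Define $\Psi_I(g)$ as the number of $M\in\mathcal M$ for which $g^{-1}M$ is a half-circle with center in $[0,1)$ and inverse radius in $I$. Any such $M$ passes within bounded distance of $gi$. Hence $\Psi_I$ is a bounded function on $\cX$. It is continuous almost everywhere, and $m(\Psi_I)>0$. For $y=1/(Q\sqrt N)$ and any integrable $f$ on $\R/\Z$, the definition gives
\begin{equation}\label{eq:unfold}
 \int_0^1f(x)\Psi_I(n(x)a(y))\df x=\sum_{\substack{a/q\in\Omega_Q^\sd\\ q/Q\in I}}\int_{a/q-y}^{a/q}f(x)\df x.
\end{equation}
Taking $f=1$, we see that the sum has $(m(\Psi_I)+o(1))/y$ terms. Since $\Psi_{(1,2]}$ is bounded, \eqref{eq:spacing} follows.

\subsection{Blocks}

Fix a real smooth $W$ supported in $[e^{-1},e]$ with $\sum_{j\in\Z}W(ye^{-j})=1$ for $y>0$. For $j\ge0$ and $x\in\R$ put
$$ B_j(s,x):=\sum_n\frac{\lambda(n)\e(nx)}{n^s}W(ne^{-j}),\qquad b_j(\tau,x):=B_j(\tfrac12+i\tau,x). $$
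Write $\Phi_\tau$ for $\Phi_w$ with $w(y)=W(y)y^{-i\tau}$. By~\eqref{eq:Kir},
\begin{equation}\label{eq:block}
 b_j(\tau,x)=e^{-ij\tau}\Phi_\tau(n(x)a(e^{-j})),\qquad b_j\ll1,\qquad\partial_xb_j\ll e^j.
\end{equation}
A slowly varying weight can be frozen on each block. For $H\ge1$ and smooth $h$, \eqref{eq:Kir} gives
\begin{equation}\label{eq:freeze}
 \sum_n\frac{\lambda(n)\e(nx)}{n^{1/2+i\tau}}W(ne^{-j})h\Big(\frac{\log n}H\Big)=h\Big(\frac jH\Big)b_j(\tau,x)+O\Big(\frac{\|h\|_{C^d[j/H-1,\,j/H+1]}}H\Big).
\end{equation}

\begin{lemma}\label{lem:pointwise}
For $x=a/q$ with $q\ge2$ and $(aN,q)=1$, and for bounded $\sigma$,
$$ L(s,x)\ll(2+|t|)^{O(1)}\,q^{\max(0,1-2\sigma)}\log q. $$
\end{lemma}

\begin{proof}
For fixed $A\ge1$ we have
$$ B_j(s,x)\ll(2+|t|)^{O(1)}e^{j(1/2-\sigma)}\min\big(1,(q^2e^{-j})^A\big). $$
The first bound is~\eqref{eq:Kir}. For the second, we write $B_j=\frac1{2\pi i}\int\widetilde W(w)e^{jw}L(s+w,x)\df w$, where $\widetilde W$ is the Mellin transform, move the contour to $\Re(s+w)=\frac12-A$, and use~\eqref{eq:FE}. Thus $\sum_jB_j(s,x)$ converges locally uniformly on $\C$. It equals $L(s,x)$ by analytic continuation, and summing the bounds gives the lemma.
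\end{proof}

\begin{lemma}\label{lem:halves}
Let $A(s,x)=\sum_{0\le j\le\cL}B_j(s,x)$. For $x$ in either family, and $s$ in a compact subset of $|\sigma-\frac12|\le\frac1{10}$,
$$ L(s,x)=A(s,x)+q^{1-2s}\sum_\pm\kappa_\pm(s)A(1-s,\pm\tilde x)+O(Q^{1/2-\sigma}). $$
\end{lemma}

\begin{proof}
Let $J=\lfloor\cL\rfloor$ and $V(y)=\sum_{j\le0}W(ye^{-j})$. The Mellin transform $\widetilde V$ decays rapidly, and its only pole is at $0$, simple with residue $1$. We have
$$ A(s,x)=\frac1{2\pi i}\int_{(1)}\widetilde V(w)e^{Jw}L(s+w,x)\df w. $$
Moving the contour to $\Re w=-1$ and using~\eqref{eq:FE}, we find
$$ L(s,x)=A(s,x)+q^{1-2s}\sum_\pm\sum_n\frac{\lambda(n)\e(\pm n\tilde x)}{n^{1-s}}V_\pm\Big(\frac{ne^J}{q^2}\Big), $$
where $V_\pm(y)=-\frac1{2\pi i}\int_{(-1)}\widetilde V(w)\kappa_\pm(s+w)y^w\df w$. Clearly $V_\pm(y)\ll y^{-1}$, and a shift to $\Re w=1/8$ gives $V_\pm(y)-\kappa_\pm(s)\ll y^{1/8}$. Both bounds persist after applying powers of $y\partial_y$. Since $q^2/e^J\asymp e^J$, \eqref{eq:Kir} shows that the $j$-th block of the sum over $n$ is
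$$ \mathbf 1_{j\le J}\,\kappa_\pm(s)B_j(1-s,\pm\tilde x)+O\big(e^{j(\sigma-1/2)-|j-J|/8}\big). $$
The errors add up to $O(Q^{\sigma-1/2})$.
\end{proof}

Combining this with~\eqref{eq:freeze} and $b_j\ll1$, we obtain for bounded $z$
\begin{equation}\label{eq:Fexp}
 F_\tau(z)=\frac1{\sqrt{C_\phi\cL}}\sum_{0\le j\le\cL}\Big(e^{z(1-j/\cL)}b_j(\tau,x)+e^{-z(1-j/\cL)}q^{-2i\tau}b_j^*(\tau,\tilde x)\Big)+O(\cL^{-1/2}),
\end{equation}
where
$$ b_j^*(\tau,x):=\kappa_+(\tfrac12+i\tau)\,b_j(-\tau,x)+\kappa_-(\tfrac12+i\tau)\,\overline{b_j(\tau,x)}. $$

Finally we record two mean square bounds. By~\eqref{eq:spacing} and the large sieve, a trigonometric polynomial $P$ of degree $O(Q)$ satisfies $\EE|P(x)|^2\ll\int_0^1|P|^2$. Blocks whose indices differ by at least $2$ have disjoint spectra. Hence, for bounded $s$ and any complex $c_j$,
\begin{equation}\label{eq:L2}
 \EE\Big|\sum_{0\le j\le\cL}c_jB_j(s,x)\Big|^2\ll\sum_{0\le j\le\cL}|c_j|^2e^{j(1-2\sigma)}.
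\end{equation}
For $s$ as in Lemma~\ref{lem:halves} this gives
\begin{equation}\label{eq:second}
 \EE|L(s,x)|^2\ll\cL\,Q^{6|\sigma-1/2|}.
\end{equation}

\section{Normal distribution for half of the series}\label{sec:half}

Fix $c>0$, distinct reals $\tau_1,\dots,\tau_r$, and complex functions $h_1,\dots,h_r\in C^1[0,c]$. Put
\begin{equation}\label{eq:S}
 S_H(x):=\frac1{\sqrt{C_\phi H}}\Re\sum_{k=1}^r\sum_{0\le j\le cH}h_k\Big(\frac jH\Big)b_j(\tau_k,x),\qquad v:=\frac12\sum_{k=1}^r\int_0^c|h_k|^2.
\end{equation}
Thus $v$ is the variance of $\Re\sum_k\int_0^ch_k\df B^{(k)}$, for independent copies $B^{(k)}$ of $B$. By~\eqref{eq:block},
\begin{equation}\label{eq:Slip}
 S_H'(x)\ll e^{cH}/\sqrt H.
\end{equation}

\begin{prop}\label{prop:half}
As $H\to\infty$, we have $\int_0^1e^{iS_H(x)}\df x\to e^{-v/2}$.
\end{prop}

\begin{proof}
By Parseval's formula, \eqref{eq:RS} and partial summation,
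$$ \int_0^1S_H^2=\frac12\sum_{k,l}\int_0^ch_k(u)\overline{h_l(u)}e^{-i(\tau_k-\tau_l)Hu}\df u+o(1)=v+o(1). $$
Fix an integer $U\ge10$. For $0\le\nu<\lfloor cH/U\rfloor$ let
$$ Y_\nu(x):=\frac1{\sqrt{C_\phi H}}\Re\sum_kh_k\Big(\frac{\nu U}H\Big)\sum_{0\le j\le U-5}b_{\nu U+j}(\tau_k,x). $$
We have dropped a proportion $O(1/U)$ of the blocks, so
\begin{equation}\label{eq:SY}
 \Big\|S_H-\sum_\nu Y_\nu\Big\|_{L^2(\R/\Z)}\ll U^{-1/2}+o(1).
\end{equation}
The frequencies $n$ of $Y_\nu$ satisfy $e^{\nu U-1}\le|n|\le e^{(\nu+1)U-4}$. In a product of distinct $Y_\nu$, the frequency coming from the last factor therefore exceeds the sum of all the others in absolute value. Consequently
$$ P:=\prod_\nu(1+iY_\nu)\qquad\text{satisfies}\qquad\int_0^1P=1. $$
Since $Y_\nu\ll U/\sqrt H$, we also have $P\ll_U1$ and, uniformly in $x$,
\begin{equation}\label{eq:McL}
 \exp\Big(i\sum_\nu Y_\nu\Big)=P\cdot\exp\Big(-\frac12\sum_\nu Y_\nu^2+o(1)\Big).
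\end{equation}

We claim that $\sum_\nu Y_\nu(x)^2$ converges for almost every $x$ to a constant $v_U$. Expand the square, use~\eqref{eq:block}, and remove the weights $h_k$ by partial summation. It then suffices to show that, for $\theta\in\R$ and bounded Lipschitz $\Psi$, the averages
$$ \frac1M\sum_{0\le\nu<M}e^{i\nu\theta}\,\Psi(g\,a(e^{-\nu U})) $$
converge to a constant at $g=n(x)$ for almost every $x$. By Birkhoff's theorem, applied to the product with a rotation, they converge for almost every $g\in\cX$. The limit is zero or an eigenfunction of a mixing map, so it is constant. The set of $g$ at which they converge to this constant is stable under right multiplication by lower unipotent matrices, since these are contracted by the flow. By Fubini's theorem, for almost every $x$ this set contains $n(x)a(y)$ for almost every $y$. The averages at $n(x)$ and at $n(x)a(y)$ differ by $O(|\log y|)$, so the claim follows on letting $y\to1$.

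The $Y_\nu$ are orthogonal, so bounded convergence and~\eqref{eq:SY} give $v_U=v+O(U^{-1/2})$. By~\eqref{eq:McL}, $\int_0^1\exp(i\sum Y_\nu)\to e^{-v_U/2}$. We conclude by~\eqref{eq:SY}, letting $U\to\infty$.
\end{proof}

\begin{prop}\label{prop:half-sd}
Take $c=1$, and let $I\subset(1,2]$ be an interval of positive length. In the family $\Omega_Q^\sd$,
$$ \EE\big(e^{iS_\cL(x)}\ \big|\ q/Q\in I\big)\to e^{-v/2}. $$
\end{prop}

\begin{proof}
Let $y=1/(Q\sqrt N)$ and $\Psi=\Psi_I/m(\Psi_I)$. By~\eqref{eq:unfold} and~\eqref{eq:Slip}, the expectation is
$$ \int_0^1e^{iS_\cL(x)}\Psi(n(x)a(y))\df x+o(1). $$
We have $n(x)a(y)n(u)=n(x+uy)a(y)$, and $S_\cL(x+uy)=S_\cL(x)+o(1)$ for bounded $u$. So for fixed $U$ we may replace $\Psi$ by $\Psi^U(g)=\frac1U\int_0^U\Psi(gn(u))\df u$, which is again bounded and continuous almost everywhere. Replacing $\Psi^U$ by $1$ then costs at most
$$ \int_0^1|\Psi^U(n(x)a(y))-1|\df x=m(|\Psi^U-1|)+o(1). $$
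The main term tends to $0$ as $U\to\infty$, by ergodicity of the horocycle flow. Proposition~\ref{prop:half} finishes the proof.
\end{proof}

\section{Independence of the two halves}\label{sec:indep}

We use the following statement \cite[Proposition~2]{BG}. For $0<\delta<3/4$ there is $\delta'>0$ with this property. Let $q$ be a large prime, and let $\nu$ be a symmetric probability measure on $G=\SL(2,\F_q)$ with $\|\nu\|_\infty<q^{-\delta}$ and $(\nu*\nu)(G_0)<q^{-\delta}$ for every proper subgroup $G_0$. Then
\begin{equation}\label{eq:BG}
 \|\nu\|_2\le q^{-3/2+\delta}\qquad\text{or}\qquad\|\nu*\nu\|_2<q^{-\delta'}\|\nu\|_2.
\end{equation}

\begin{prop}\label{prop:indep}
Fix $0<\eta<1/2$, and let $q$ be prime. Let $f,g:\F_q\to\C$ be bounded by $1$, and suppose that both change by at most $\eps$ under each of the shifts $a\mapsto a+h$ with $1\le h\le q^\eta$. Then, as $q\to\infty$,
$$ \frac1q\sum_{a\ne0}f(a)g(\tilde a)=\frac1{q^2}\sum_af(a)\sum_bg(b)+O(\eps)+o(1), $$
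uniformly in $f$ and $g$.
\end{prop}

\begin{proof}
Extend $f$ and $g$ by zero to the projective line, and let $\iota$ be the involution $a\mapsto-1/(Na)$. The matrix
$$ \gamma_h=\begin{pmatrix}1&0\\-Nh&1\end{pmatrix}\begin{pmatrix}1&h\\0&1\end{pmatrix}\qquad\text{satisfies}\qquad\iota\gamma_ha=\iota(a+h)+h. $$
Let $\mu$ be the uniform measure on the $\gamma_h$ with $1\le h\le q^\eta$. After the change of variable $a\mapsto a+h$, the left-hand side becomes
$$ \frac1q\sum_af(a)\sum_\gamma\mu(\gamma)\,g(\iota\gamma a)+O(\eps). $$
It therefore suffices to show that $\|\pi(\mu)\|=o(1)$, uniformly over the non-trivial irreducible unitary representations $\pi$ of $G$.

By Dickson's classification, a proper subgroup of $G$ has order at most $120$, or has an orbit of at most two points on the projective line over $\F_{q^2}$. For points $\xi,\xi'$ of that line, the equation $\iota\gamma_h\xi=\xi'$ has at most two solutions $h$. Indeed it reads $N(\xi+h)(\xi'-h)=-1$ if both points are finite, and it has at most one solution otherwise. Hence every coset of a proper subgroup has $\mu$-measure $O(q^{-\eta})$. The same bound then holds for all convolution powers of $\nu=\mu*\check\mu$, where $\check\mu(\gamma)=\mu(\gamma^{-1})$.

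Iterating~\eqref{eq:BG} with $\delta=\eta/2$, we find $k\ll_\eta1$ with $\|\nu^{*k}\|_2\le q^{-5/4}$. Since $\dim\pi\ge(q-1)/2$, Plancherel's formula gives
$$ \frac{q-1}2\,\|\pi(\mu)\|^{4k}\le|G|\,\|\nu^{*k}\|_2^2\le q^{1/2}. \qedhere $$
\end{proof}

\section{Convergence to Gaussian analytic functions}\label{sec:limit}

A sequence of random holomorphic functions with locally bounded second moments is tight, by Cauchy's formula and Montel's theorem. In particular $F_\tau$ is tight in both families, by~\eqref{eq:second}. So it is enough to identify the limit law of every real linear form in finitely many values.

\subsection{Proof of Theorem~\ref{thm:local}}

Fix finitely many complex numbers $c_{kl}$ and points $w_l$, and put $p_k(u)=\sum_lc_{kl}e^{w_lu}$. We must show that
$$ Z:=\Re\sum_{k,l}c_{kl}F_{\tau_k}(w_l) $$
is asymptotically centered normal, with variance $\frac12\sum_k\int_{-1}^1|p_k|^2$. Passing to a subsequence, we may assume that $q^{-2i\tau_k}\to\zeta_k$ for each $k$.

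By~\eqref{eq:Fexp} and~\eqref{eq:L2}, we have $Z=S(x)+S^*(\tilde x)+o(1)$ in mean square, where $S$ and $S^*$ are sums of the form~\eqref{eq:S} with $H=\cL$ and $c=1$. In $S$, the function attached to the height $\tau_k$ is $p_k(1-u)$. In $S^*$, the functions attached to $-\tau_k$ and $\tau_k$ are respectively
$$ \zeta_k\kappa_+(\tfrac12+i\tau_k)p_k(u-1)\qquad\text{and}\qquad\overline{\zeta_k\kappa_-(\tfrac12+i\tau_k)p_k(u-1)}. $$
The heights $\pm\tau_k$ are all distinct, except when $\tau_k=0$, and then one of the two functions vanishes by~\eqref{eq:kappa}. Using~\eqref{eq:kappa} again, the variances attached to $S$ and $S^*$ are
$$ v=\frac12\sum_k\int_0^1|p_k|^2,\qquad v^*=\frac12\sum_k\int_{-1}^0|p_k|^2. $$

Now fix a small $\eta>0$ and replace $c=1$ by $c=1-\eta$. By~\eqref{eq:L2} this changes $S$ and $S^*$ by $O(\sqrt\eta)$ in $L^2$ norm, and it changes $v$ and $v^*$ by $O(\eta)$. By~\eqref{eq:Slip}, the functions
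$$ f(a)=e^{iS(a/q)},\qquad g(b)=e^{iS^*(b/q)} $$
now satisfy the hypothesis of Proposition~\ref{prop:indep} with $\eps\ll\cL^{-1/2}$. Their means differ by $o(1)$ from the integrals in Proposition~\ref{prop:half}. Therefore
$$ \EE\,e^{iZ}=e^{-(v+v^*)/2}+O(\sqrt\eta)+o(1). $$
Letting $\eta\to0$ proves the theorem, since the $c_{kl}$ are arbitrary. \qed

\subsection{Proof of Theorem~\ref{thm:meso}}

Let $z$ lie in a compact subset of $\{\Re z>0\}$, and put $s=\frac12+i\tau+z/H$. By~\eqref{eq:L2}, the dual sums in Lemma~\ref{lem:halves} contribute a term of mean square $O(Hq^{-2\Re z/H})=o(H)$. The blocks with $j>cH$ in $A(s,x)$ contribute a term of mean square $O(He^{-2c\Re z})$. By~\eqref{eq:freeze}, the other blocks add up to
$$ \sum_{0\le j\le cH}e^{-jz/H}b_j(\tau,x)+O(1). $$
Since $e^{cH}=o(q)$, \eqref{eq:Slip} allows us to replace $\Omega_q$ by Lebesgue measure. We apply Proposition~\ref{prop:half} and let $c\to\infty$. Second moments are locally bounded after normalization, so
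$$ \frac1{\sqrt{C_\phi H}}L\Big(\frac12+i\tau+\frac zH,x\Big)\longrightarrow\mathcal B(z):=\int_0^\infty e^{-zu}\df B(u) $$
in law on $\{\Re z>0\}$. By Hurwitz's theorem the zeros converge in law as well.

The covariance of $\mathcal B$ is $1/(z+\bar w)$. In the coordinate $\zeta=(1-z)/(1+z)$, the function $(1+z)\mathcal B(z)/\sqrt2$ has covariance $1/(1-\zeta\bar\zeta')$. It is thus a power series in $\zeta$ with independent standard complex Gaussian coefficients. By the theorem of Peres and Vir\'ag~\cite{PV}, its zeros are determinantal with kernel $\pi^{-1}(1-\zeta\bar\zeta')^{-2}$, the Bergman kernel of the disc. This corresponds to the Bergman kernel $\pi^{-1}(z+\bar w)^{-2}$ of the half-plane. \qed

\subsection{The self-dual family}

Let $\phi$ be as in Theorem~\ref{thm:sd}. Put $\omega_\tau=q^{i\tau}\kappa_+(\frac12+i\tau)^{-1/2}$, for a fixed choice of square root, and
$$ \cH(z):=\int_0^1e^{zu}\df B(u)+\int_0^1e^{-zu}\df\overline{B(u)}. $$

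\begin{prop}\label{prop:sd}
For $\tau_1\ne\tau_2$ and $x$ uniform in $\Omega_Q^\sd$, the pair $(\omega_{\tau_1}F_{\tau_1},\omega_{\tau_2}F_{\tau_2})$ converges in law to two independent copies of $\cH$.
\end{prop}

\begin{proof}
Since $\tilde x=-x$ and $\kappa_-=0$, formula~\eqref{eq:Fexp} becomes
$$ \omega_\tau F_\tau(z)=\frac1{\sqrt{C_\phi\cL}}\sum_{0\le j\le\cL}\Big(e^{z(1-j/\cL)}\omega_\tau b_j(\tau,x)+e^{-z(1-j/\cL)}\,\overline{\omega_\tau b_j(\tau,x)}\Big)+o(1). $$
Hence $\Re\sum_{k,l}c_{kl}\omega_{\tau_k}F_{\tau_k}(w_l)$ is, up to $o(1)$, the sum $S_\cL(x)$ with $c=1$ and
$$ h_k(u)=\omega_{\tau_k}\sum_l\Big(c_{kl}e^{w_l(1-u)}+\overline{c_{kl}e^{-w_l(1-u)}}\Big). $$
The associated variance $v$ does not depend on the phases $\omega_{\tau_k}$, and it is the variance of the same linear form in two independent copies of $\cH$.

It remains to freeze the phases. Pass to a subsequence along which each $Q^{i\tau_k}$ converges, and cut $(1,2]$ into intervals of length at most $\eps$. When $q/Q$ lies in one of them, $\omega_{\tau_k}$ is constant up to $O(\eps)+o(1)$. By~\eqref{eq:L2}, freezing it costs $O(\eps)+o(1)$ in $L^2$ norm. We apply Proposition~\ref{prop:half-sd} on each interval and let $\eps\to0$.
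\end{proof}

\section{Clusters of zeros and $n$-level densities}\label{sec:clusters}

\begin{prop}\label{prop:cluster}
Fix $\tau\in\R$ and $R_0,A\ge1$, and let $\cN$ be the number of zeros of $F_\tau$ in $|z|\le R_0$. In either family,
$$ \PP(\cN\ge k)\ll k^{-A} $$
uniformly for $k\ge1$ and large $Q$.
\end{prop}

\begin{proof}
Jensen's formula and Lemma~\ref{lem:pointwise} give $\cN\ll\cL$, because $|L(s,x)|\ge1/2$ for large $\sigma$. We may therefore assume that $k$ is large and that $k\ll\cL$. Let $\mathcal E$ be the event $\cN\ge k$, and put $s_0=\frac12+i\tau$.

\smallskip\noindent\emph{Step 1: a cluster makes $L$ small on a disc.} Let $r=\sqrt k/\cL$, and let $M$ be the maximum of $|L(s,x)|$ on $|s-s_0|=r$. Cauchy's formula on the circle of radius $2r$ and~\eqref{eq:second} give $\EE M\ll\sqrt\cL\,e^{6\sqrt k}$. On $\mathcal E$, there are $k$ zeros in the disc $|s-s_0|\le r/40$. Dividing by them and using the maximum principle, we get $|L(s,x)|\le(2/39)^kM$ on this disc. Thus
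\begin{equation}\label{eq:small}
 \EE\big(\mathbf 1_{\mathcal E}|L(s,x)|\big)\ll10^{-k}\sqrt\cL\qquad(|s-s_0|\le r/40).
\end{equation}

\smallskip\noindent\emph{Step 2: many pieces of the series are small.} With $c_0$ as in~\eqref{eq:horo}, let $\theta=c_0/4$ and $D=8/c_0$. Fix a non-zero smooth $h$ supported in $[1,1+\theta]$, and write $h(u)=\int_\R\hat h(\xi)e^{-i\xi u}\df\xi$. Consider the scales
$$ H_l=D^l\cL k^{-1/4}\qquad(1\le l\le l_0), $$
where $l_0$ is the largest integer with $H_{l_0}\le\cL/3$. Then $l_0\asymp\log k$ and $H_1\gg\cL^{3/4}\gg k^{3/4}$. Put
$$ T_l(x):=\frac1{\sqrt{H_l}}\sum_jh\Big(\frac j{H_l}\Big)b_j(\tau,x). $$
By~\eqref{eq:freeze}, Mellin inversion and a contour shift,
$$ \sqrt{H_l}\,T_l(x)=\int_\R\hat h(\xi)L\Big(s_0+\frac{i\xi}{H_l},x\Big)\df\xi+O(1). $$
For $|\xi|\le k^{1/4}/40$ we use~\eqref{eq:small}. For $k^{1/4}/40<|\xi|\le H_l$ we use~\eqref{eq:second}, and for $|\xi|>H_l$ we use Lemma~\ref{lem:pointwise}. Since $\hat h$ decays rapidly, the expectation of $\mathbf 1_{\mathcal E}$ times the modulus of the integral is
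$$ \ll k^{-A-2}\sqrt\cL\ll k^{-A-1}\sqrt{H_l}. $$
Fix a small $\eps>0$. By Markov's inequality,
$$ \PP(\mathcal E)\le\PP\big(|T_l(x)|\le\eps/2\text{ for all }l\le l_0\big)+O_\eps(k^{-A}). $$
Let $\chi$ be a Lipschitz function on $\C$ with $\mathbf 1_{|z|\le\eps}\le\chi\le\mathbf 1_{|z|\le2\eps}$, and set
$$ I_l:=\int_0^1\chi(T_1(x))\cdots\chi(T_l(x))\df x,\qquad I_0:=1. $$
By~\eqref{eq:block} we have $T_l'\ll e^{2H_l}\le Q^{2/3}$, so $T_l$ varies by $o(1)$ on arcs of length $1/Q$. Hence~\eqref{eq:spacing} gives
\begin{equation}\label{eq:PE}
 \PP(\mathcal E)\ll_\eps I_{l_0}+k^{-A}.
\end{equation}

\smallskip\noindent\emph{Step 3: the pieces are nearly independent.} By~\eqref{eq:block}, $\chi(T_l(x))=\Psi_l(n(x)a(e^{-H_l}))$, where
$$ \Psi_l(g)=\chi\Big(\frac1{\sqrt{H_l}}\sum_jh\Big(\frac j{H_l}\Big)e^{-ij\tau}\Phi_\tau\big(g\,a(e^{H_l-j})\big)\Big). $$
Only the terms with $0\le j-H_l\le\theta H_l$ occur, so $\|\Psi_l\|_\Lip\ll_\eps e^{\theta H_l}$. The product $f$ of the factors $\chi(T_{l'})$ with $l'<l$ satisfies $\|f\|_\Lip\ll_\eps e^{2H_l/D}$. Applying~\eqref{eq:horo} to this $f$ and to the constant function, we obtain
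$$ I_l=I_{l-1}\int_0^1\chi(T_l(x))\df x+O_\eps(e^{-c_0H_l/2}). $$
By Proposition~\ref{prop:half}, the law of $T_l$ tends to a fixed non-degenerate complex Gaussian law as $H_l\to\infty$. The last integral is therefore $O(\eps^2)+o(1)$, uniformly in $l$ and $k$. It is at most $\eps$ if $\eps$ is small and $Q$ is large. By induction,
$$ I_{l_0}\le\eps^{l_0}+O_\eps(e^{-c_0H_1/2}). $$
Since $l_0\gg\log k$ and $H_1\gg k^{3/4}$, this is $O(k^{-A})$ when $\eps$ is small enough in terms of $A$. We conclude by~\eqref{eq:PE}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:levels}]
By Hurwitz's theorem, the sum of $f$ over $n$-tuples of zeros with distinct indices is a continuous function of a non-zero entire function. By Theorem~\ref{thm:local} it converges in law to the same sum for $\cG$. It is bounded by $\|f\|_\infty\cN^n$ for a suitable $R_0$, so it is uniformly integrable by Proposition~\ref{prop:cluster}. Hence the expectations converge. The matrix $M_0$ is invertible at distinct points, because the functions $e^{w_ku}$ are linearly independent. The stated density is then the joint intensity of the zeros of a Gaussian analytic function with covariance $K$, by \cite[Corollary~3.4.2]{HKPV}.
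\end{proof}

\section{Counting zeros}\label{sec:count}

The local laws give lower bounds for the number of zeros of each kind. Since these bounds add up to the total number of zeros, they are asymptotic formulas.

\subsection{The total count}

\begin{lemma}\label{lem:total}
For fixed $T>0$ we have $N(T,a/q)\sim\frac{2T}\pi\log q$ as $q\to\infty$, uniformly for $(aN,q)=1$.
\end{lemma}

\begin{proof}
Along any sequence of such fractions $x$, consider the subharmonic functions $u_x(s)=\log|L(s,x)|/\log q$. By Lemma~\ref{lem:pointwise}, $u_x\le u_0+o(1)$ locally uniformly, where $u_0(s)=\max(0,1-2\sigma)$.

Choose $\sigma_1>1$ so large that $|L(\sigma_1,\cdot)|\ge1/2$, and such that $X^\pm(1-\sigma_1)\ne0$. On the real axis $L^+$ is real and $L^-$ is imaginary, so $|L|^2=|L^+|^2+|L^-|^2$ there. Then~\eqref{eq:FEpm} gives $|L(1-\sigma_1,x)|\gg q^{2\sigma_1-1}$. Thus $u_x\to u_0$ at the two points $\sigma_1$ and $1-\sigma_1$.

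By the compactness theorem for subharmonic functions \cite[Theorem~4.1.9]{Ho}, every subsequence has a further subsequence converging in $L^1_{\mathrm{loc}}$ to a subharmonic $u$, with $\limsup u_x\le u$ everywhere. So $u\le u_0$, with equality at both points. The maximum principle on each side of the critical line gives $u=u_0$ there. Taking Laplacians, the counting measure of the zeros, divided by $\log q$, converges vaguely to $\frac1{2\pi}\Delta u_0$. This is the measure $\df t/\pi$ on the critical line.
\end{proof}

\subsection{From local to global}

\begin{lemma}\label{lem:global}
For each $x$ in one of the families, let $\mathcal Z_x$ be a submultiset of the zeros of $L(s,x)$ in the critical strip. Let $n_\tau$ be the number of its elements with $0<(\gamma-\tau)\cL<1$. Suppose that, whenever $|\tau|\ne|\tau'|$, the pair $(n_\tau,n_{\tau'})$ converges in law to two independent copies of a fixed variable $Y$ of finite mean. Then for every $\eps>0$, with probability tending to $1$,
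$$ \#\{\beta+i\gamma\in\mathcal Z_x:|\gamma|\le T\}\ge(\pi\,\EE Y-\eps)\,N(T,x). $$
\end{lemma}

\begin{proof}
Fix $M>0$ and $0<T'<T$. A zero is counted by $n_\tau$ for $\tau$ in an interval of length $1/\cL$. So the left-hand side is at least
$$ \cL\int_{-T'}^{T'}\min(n_\tau,M)\df\tau. $$
By bounded convergence, the integral has mean tending to $2T'\,\EE\min(Y,M)$ and variance tending to $0$. We use Lemma~\ref{lem:total}, and let $M\to\infty$ and $T'\to T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:distance}]
The zeros of $\cG$ have intensity $\frac1{4\pi}\Delta\log K(z,z)$, by \cite[\S2.4]{HKPV}, and this is~\eqref{eq:R1}. Almost surely, then, $\cG$ has no zero on the boundary of a given rectangle. The expected number of its zeros with $|\Re z|\le v$ and $0<\Im z<1$ is
$$ \frac1{4\pi}\Big[2\coth2u-\frac1u\Big]_{-v}^{v}=\frac{\Lambda(v)}\pi,\qquad\Lambda(v):=\coth2v-\frac1{2v}. $$
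By Theorem~\ref{thm:local} and Hurwitz's theorem, Lemma~\ref{lem:global} applies to the zeros with $|\beta-\frac12|\cL\le v$, and also to those with $v<|\beta-\frac12|\cL\le v'$. With probability tending to $1$, their proportions are at least $\Lambda(v)-\eps$ and $\Lambda(v')-\Lambda(v)-\eps$. The two proportions add up to at most $1$, and $\Lambda(v')\to1$ as $v'\to\infty$. This proves the first claim. The second follows because $\Lambda(v)\to0$ as $v\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sd}}

The law of $\cH$ is invariant under vertical translations, since $e^{itu}\df B(u)$ has the same law as $\df B(u)$. On the imaginary axis, $t\mapsto\cH(it)$ is a smooth real stationary Gaussian process with covariance $2\sin t/t$. Its zeros are almost surely simple. By Rice's formula \cite[Chapter~3]{AW}, their expected number per unit length is
$$ \frac1\pi\Big(\int_0^1u^2\df u\Big)^{1/2}=\frac1{\pi\sqrt3}. $$

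Next we count all the zeros of $\cH$. Their expected counting measure is $\frac1{2\pi}\Delta\,\EE\log|\cH(z)|$, and $\EE\log|\cH(z)|$ is a convex function of $u=\Re z$ alone. As $\cH(z)$ is a centered Gaussian vector in $\R^2$,
$$ \EE\log|\cH(z)|=\tfrac12\log\EE|\cH(z)|^2+O(1)=\tfrac12\log\frac{\sinh2u}u+O(1). $$
The slopes of this convex function at $\pm\infty$ are therefore $\pm1$. So the expected number of zeros in a horizontal strip of height $1$ is $1/\pi$. Those off the imaginary axis account for $(1-1/\sqrt3)/\pi$.

For $x\in\Omega_Q^\sd$, formula~\eqref{eq:FE} shows that the zeros of $F_\tau$ in a fixed bounded region are symmetric under $z\mapsto-\bar z$ when $Q$ is large. Suppose that functions with this symmetry converge to a function whose zeros on the axis are simple. A small disc around such a zero eventually contains exactly one zero, which lies on the axis by symmetry. Zeros which converge to a point off the axis are eventually off the axis.

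Now take a rectangle $|\Re z|<v$, $0<\Im z<1$. For all but countably many $v$, its boundary almost surely contains no zero of $\cH$. By Proposition~\ref{prop:sd} and the previous paragraph, Lemma~\ref{lem:global} applies to the simple zeros on the critical line, and to the zeros with $0<|\beta-\frac12|\cL<v$. Take $v$ large. With probability tending to $1$, the simple critical zeros make up a proportion at least $1/\sqrt3-\eps$ of $N(T,x)$, and the zeros off the line a proportion at least $1-1/\sqrt3-\eps$. Both assertions of the theorem follow. \qed

\end{document}
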